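# Quotients of Poisson Boundaries: A Factor Theorem for Lamplighter, Baumslag–Solitar and Other Affine Groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all equivariant quotients of the Poisson boundary for random walks of finite first moment on a class of metabelian groups. The class contains the lamplighter groups $\mathbb Z_p\wr\mathbb Z$, the lattices in Sol, and all finitely generated groups of rational affine maps. Every quotient is obtained by dividing by a closed subgroup, even when the harmonic measure is singular. In particular, the Poisson boundaries of $\mathbb Z_p\wr\mathbb Z$, of $BS(1,p)$ and of $\mathbb Z^2\rtimes\mathbb Z$ are prime whenever they are nontrivial. For the first two groups, Björklund, Hartman and Oppelmayer had shown this for walks with absolutely continuous harmonic measure.

*Mathematics Subject Classification.* Primary 60B15, 60J50, 37A40. Secondary 20F16, 28A80.

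*Key words.* Random walks, boundaries, factor theorem, entropy, singular measures.

## 1. Introduction

Let $\Gamma$ be a countable group, and let $\mu$ be a probability measure whose support generates $\Gamma$ as a group. Take independent elements $Y_1,Y_2,\dots$ with law $\mu$ and put $X_n:=Y_1\cdots Y_n$. Following Furstenberg (1973), a **boundary** of this walk is a random point $b=\beta(Y_1,Y_2,\dots)$ of a standard Borel $\Gamma$-space such that
$$\beta(Y_1,Y_2,\dots)=Y_1\,\beta(Y_2,Y_3,\dots)\quad\text{a.s.}$$
Two boundaries are identified when they generate the same $\sigma$-field modulo null sets. The law of $b$ is its **harmonic measure**, and each bounded Borel function $f$ gives a bounded harmonic function $\gamma\mapsto\mathbf E f(\gamma b)$. The largest boundary is the **Poisson boundary**, and the others are its equivariant quotients. A nontrivial boundary is **prime** if it has no quotients other than itself and a point.

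Much of the subject concerns showing that a boundary in plain view is the largest one. For lamplighter groups over $\mathbb Z^d$, Kaimanovich and Vershik (1983) proposed the final configuration of lamps. This was confirmed for walks with drift by Kaimanovich (1991, 2001), for simple random walk by Erschler (2011) when $d\ge5$, and by Lyons and Peres (2021) when $d\ge3$. Frisch and Silva (2023) treated far more general measures. Kaimanovich (1991) also handled polycyclic groups and $BS(1,2)$. Brofferio (2006) and Schapira (2009) did the same for rational affine maps and for triangular matrices over number fields.

It is harder to list all the boundaries, because a measurable quotient has no evident reason to be geometric. The model result is the factor theorem of Margulis (1978). For an irreducible lattice in a semisimple Lie group of higher rank, every quotient of the flag manifold, taken with Lebesgue measure, is a partial flag manifold. Bader and Shalom (2006) proved an analogue for lattices in products. In contrast, the boundaries of a free group can realize a whole Cantor set of entropies (Tamuz and Zheng, 2019).

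Björklund, Hartman and Oppelmayer (2020) gave the first random walks on countable groups with a prime Poisson boundary. These are walks on lamplighter and Baumslag–Solitar groups, with steps chosen to make the harmonic measure absolutely continuous on a local field. In that situation translations act continuously on measurable functions, so a $\sigma$-field invariant under a dense set of translations is invariant under all of them. Harmonic measures are often singular, however (Erdős, 1939; Brieussel and Tanaka, 2015), and then this argument is unavailable.

We prove a factor theorem that assumes nothing about the harmonic measure.

Let $E$ be a finite product of finite-dimensional vector spaces over local fields. An **affine map** of $E$ has the form $\gamma x=a(\gamma)x+t(\gamma)$, where $a(\gamma)$ is invertible and acts linearly on each factor. Let $\Gamma$ be a finitely generated group of affine maps whose group of linear parts, $Q:=a(\Gamma)$, is abelian. Then $E$ splits into $Q$-invariant subspaces $E_j$ such that all eigenvalues of each $q\in Q$ on $E_j$ have the same absolute value, $e^{\ell_j(q)}$. When $\mu$ has a finite first moment in the word metric, put
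$$\lambda_j:=\mathbf E\,\ell_j(a(Y_1)),\qquad E^-:=\bigoplus_{\lambda_j<0}E_j,\qquad E^+:=\bigoplus_{\lambda_j\ge0}E_j .$$
Write $x^-$ for the projection of $x\in E$ to $E^-$. The group $\Gamma$ acts on $E^-=E/E^+$, and the limit
$$\xi:=\lim_{n\to\infty}(X_n0)^-$$
exists a.s. For each closed $Q$-invariant subgroup $K$ of $E^-$, the coset $\xi+K$ is a boundary. Our main result is that there are no others.

**Theorem 1.1.** *Let $\Gamma$ be a finitely generated group of affine maps of $E$ with commuting linear parts. Suppose that $\Gamma$ maps some discrete subgroup $R$ of $E$ onto itself. Let $\mu$ be a probability measure of finite first moment whose support generates $\Gamma$. Then every boundary of the $\mu$-walk is $\xi+K\in E^-/K$ for some closed $Q$-invariant subgroup $K$ of $E^-$.*

The discreteness hypothesis holds for every finitely generated group of affine maps over a global field: take for $R$ the vectors with $S$-integer coordinates, for a suitable finite set $S$ of places. The theorem includes the statement that $\xi$ is the Poisson boundary, which is known in the cases cited above. We do not use that statement in the proof. Different subgroups $K$ may give the same boundary.

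Write $\mathbb Z_p:=\mathbb Z/p\mathbb Z$, and let $BS(1,p)$ be the group generated by $x\mapsto px$ and $x\mapsto x+1$.

**Corollary 1.2.** *Let $\mu$ have finite first moment and generate $\Gamma$.*

(a) *Suppose that $\Gamma$ is $\mathbb Z_p\wr\mathbb Z$ or $BS(1,p)$ with $p$ prime, or $\mathbb Z^2\rtimes_A\mathbb Z$ with $A$ hyperbolic. If the projection of $\mu$ to $\mathbb Z$ has nonzero mean, then the Poisson boundary is prime. Otherwise it is trivial.*

(b) *Suppose that $\Gamma$ is a finitely generated group of affine maps of $\mathbb Q$. For each place $v$ with $\mathbf E\log|a(Y_1)|_v<0$, let $\xi_v$ be the limit of $X_n0$ in $\mathbb Q_v$. Then every boundary is a subfamily of the $\xi_v$.*

(c) *Suppose that $\Gamma=\mathbb Z^d\rtimes_A\mathbb Z$, where $A$ has infinite order and no repeated eigenvalue. Then there are at most $2^d$ boundaries.*

The theorem also applies to the singular Bernoulli convolutions of Erdős (1939).

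**Corollary 1.3.** *Let $\theta$ be a Pisot number and let $\nu$ be the law of $\sum_{k\ge0}\pm\theta^{-k}$, with independent fair signs. Let $\Gamma$ be generated by the maps $x\mapsto x/\theta\pm1$. If a Borel function $f\colon\mathbb R\to\mathbb R$ is not $\nu$-a.e. constant, then the functions $f\circ\gamma$, $\gamma\in\Gamma$, separate the points of a set of full $\nu$-measure.*

Here is the idea of the proof. Given a boundary $b$, resample $\xi$ conditionally on $b$ and record the displacement $w$. If $w$ were independent of the starting point, we could repeat the move. The theorem of Choquet and Deny (1960) would then spread the point along the subgroup generated by the values of $w$.

In reality $w$ does depend on the starting point. But, like any function of the path, it depends mostly on the first few steps, and a random translation drawn from a Følner set erases those steps from the point. After such a translation, $w$ is nearly independent of the point. The translation cannot decrease the amount of information that $b$ carries beyond $\xi+K$. Discreteness lets us choose one translation that works at all scales, with no excess entropy.

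Several ingredients are borrowed. We compare boundaries by entropy, as in Kaimanovich and Vershik (1983) and Kaimanovich (2000). We reveal the linear part of the walk only at multiples of a large time, as Lyons and Peres (2021) do with the base walk. The principle that repeated convolution fills out a subgroup scale by scale goes back to Lindenstrauss, Meiri and Peres (1999) and Hochman (2014).

Our method does not classify the boundaries of simple random walk on $\mathbb Z_2\wr\mathbb Z^d$ for $d\ge3$, nor those of general polycyclic groups. We leave both problems open.

Section 2 collects elementary facts. Section 3 proves the invariance obtained from a random translation. Theorem 1.1 is proved in Section 4, and the corollaries in Section 5.

## 2. Preliminaries

We keep the hypotheses of Theorem 1.1. Let $M$ be the group of translations in $\Gamma$, identified with a $Q$-invariant subgroup of $R$. Note that $t(\Gamma)\subset R$ and that $qR=R$ for $q\in Q$. Let $|\cdot|$ denote word length in $\Gamma$, and also in $Q$ for the image of the generating set. The letters $C$ and $D$ stand for positive constants that may change from line to line.

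The algebra generated by $Q$ on each factor of $E$ is a finite product of local algebras. This gives the splitting into the $E_j$ and shows that each $\ell_j$ is a homomorphism. Put a norm on each $E_j$ and give $E$ the maximum of these norms. Over a finite extension of the field, each generator of $Q$ acts on each joint generalized eigenspace as a scalar times a unipotent matrix. Hence
$$\|q|_{E_j}\|\le C(1+|q|)^Ce^{\ell_j(q)},\qquad \|t(\gamma)\|\le e^{C|\gamma|}.\tag{2.1}$$
Since $|Y_k|=o(k)$ a.s., the strong law of large numbers shows that
$$\xi=\sum_{k\ge1}a(X_{k-1})\,t(Y_k)^-$$
converges a.s. From now on, $\|q\|$ is the operator norm on $E^-$, and $B_\rho$ is the closed ball of radius $\rho$ about $0$ in $E^-$.

We write $H$ for Shannon entropy and $I$ for mutual information. A nonnegative integer variable with mean $s$ has entropy at most $1+\log(1+s)$. Balls in $\Gamma$ grow at most exponentially and balls in $Q$ at most polynomially, so
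$$H(Y_1)<\infty,\qquad H(a(X_n))=O(\log n).\tag{2.2}$$

For a boundary $b=\beta(Y_1,Y_2,\dots)$, put $b_n:=\beta(Y_{n+1},Y_{n+2},\dots)$. Then $b=X_nb_n$, and $b_n$ is independent of $(Y_1,\dots,Y_n)$. Put $h(b):=I(Y_1;b)$; this is the Furstenberg entropy of $b$. The next lemma is standard.

**Lemma 2.1.** *Let $b$ and $\zeta$ be boundaries, with $\zeta$ a function of $b$. Then*
$$I(X_n;b\mid\zeta)=n\big(h(b)-h(\zeta)\big).$$
*If $h(b)=h(\zeta)$, then $b$ is a function of $\zeta$.*

*Proof.* Given $Y_1,\dots,Y_{k-1}$, the points $b$ and $b_{k-1}$ determine each other. The chain rule therefore gives $I(Y_1,\dots,Y_n;b)=nh(b)$. This also equals $I(X_n;b)$, because $b=X_nb_n$. The same holds for $\zeta$, and subtracting gives the formula.

If the entropies agree, then $b$ is conditionally independent of $(Y_1,\dots,Y_n)$ given $\zeta$, for every $n$. It is then conditionally independent of the whole path given $\zeta$, and hence of itself. ∎

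We write $\mathrm{TV}$ for total variation distance, normalized to be at most $1$. When applied to random variables, it refers to their laws. We need only the following form of the Choquet–Deny argument.

**Lemma 2.2.** *Let $\sigma$ and $\sigma_1$ be probability measures on an abelian Polish group, with $\sigma\ge p(\delta_0+\sigma_1)/2$ for some $p>0$. Then $\mathrm{TV}(\sigma^{*r},\sigma^{*r}*\sigma_1)\to0$ as $r\to\infty$.*

*Proof.* Write $\sigma=p(\delta_0+\sigma_1)/2+(1-p)\sigma_2$. Condition on the number $N$ of the $r$ steps that use the first term. The number of steps with law $\sigma_1$ is then binomial with parameters $(N,1/2)$. Adding one to it changes its law by $O((N+1)^{-1/2})$ in total variation. Finally, $N\to\infty$ in probability. ∎

Fix a partition $\mathcal P$ of $E^-$ into **cells** of diameter at most $1$. We take products of small congruent half-open cubes in the archimedean factors and cosets of the unit ball in the others. Then
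$$\text{a set of diameter at most $\rho$ meets at most $C(1+\rho)^D$ cells.}\tag{2.3}$$
Since $R$ is discrete, a subset of $E$ of diameter at most $\rho$ likewise contains at most $C(1+\rho)^D$ points of $R$. For $q\in Q$, let $[x]_q$ be the member of $q\mathcal P$ that contains $x$. Let $[x]$ be the member of $\mathcal P$ that contains $x$.

Let $K$ be a closed $Q$-invariant subgroup of $E^-$. Let $\Delta(q)$ be the factor by which $q$ multiplies Haar measure on $K$. Thus $\log\Delta$ is a homomorphism from $Q$ to $\mathbb R$.

**Lemma 2.3.** *Let $q\in Q$ satisfy $\|q\|\le1$.*

(i) *There is a finite set $\mathcal A\subset K\cap B_1$ with $|\mathcal A|\ge1/\Delta(q)$ such that $\|q^{-1}(y-y')\|>1$ for all distinct $y,y'\in\mathcal A$.*

(ii) *The intersection of any coset of $K$ with $B_\rho$ is covered by at most $C(1+\rho)^D/\Delta(q)$ translates of $qB_2$.*

*Proof.* Normalize Haar measure so that $K\cap B_1$ has measure $1$.

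For (i), take a maximal set with the stated separation. It is finite by compactness. The sets $y+q(K\cap B_1)$, $y\in\mathcal A$, cover $K\cap B_1$, and each has measure $\Delta(q)$.

For (ii), transport Haar measure to the coset. Each cell meets the coset in a set of measure at most $1$. By (2.3), the part of the coset in $B_{\rho+1}$ has measure at most $C(1+\rho)^D$. Now take a maximal subset of the intersection with $B_\rho$ whose distinct points satisfy $\|q^{-1}(y-y')\|>2$. The sets $y+q(K\cap B_1)$ are disjoint and lie in $B_{\rho+1}$, which bounds their number. The sets $y+qB_2$ cover the intersection. ∎

## 3. Invariance after a Random Translation

Fix a boundary $b$ with values in a space $\Omega$.

We may assume that $\mu$ gives positive mass to the identity. If it does not, replace $\mu$ by $(\delta_{\rm id}+\mu)/2$ and compute $b$ after deleting the identity steps. This changes neither $E^-$ nor the joint law of $(b,\xi)$, and the conclusion of Theorem 1.1 depends only on these.

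Let $\xi'$ be a random point that, conditionally on $b$, is independent of the path and has the same law as $\xi$. Put
$$w:=\xi'-\xi,$$
and let $\varpi$ be the law of $w$. **Define $K$ to be the smallest closed $Q$-invariant subgroup of $E^-$ that contains the support of $\varpi$.** Put $\zeta:=\xi+K$.

The cosets $\xi+K$ and $\xi'+K$ are conditionally independent given $b$, and they are a.s. equal. Therefore $\zeta$ is a function of $b$. We must prove the converse. Replacing $b$ by $(b,\zeta)$, we may assume that $\zeta$ is the image of $b$ under a $\Gamma$-equivariant map defined on all of $\Omega$. This does not change $\varpi$.

In what follows, $u$ is a finitely supported random element of $M$, independent of the path and of $\xi'$. For a finite set $\Phi\subset M$ and an integer $N\ge1$, call $u$ **$(\Phi,N)$-invariant** if
$$\mathrm{TV}(u,u+f)\le1/N\qquad\text{for all }f\in\Phi .$$
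A statement holds **for all sufficiently invariant $u$** if there is a pair $(\Phi,N)$ such that it holds for every $(\Phi,N)$-invariant $u$. Limits as $u$ becomes invariant are understood in the same way.

**Lemma 3.1.** *Let $g,g'\in\Gamma$ and $\delta>0$. For each sufficiently large $L$, we have $\mathrm{TV}(ugX_L,\,ug'X_L)\le\delta$ for all sufficiently invariant $u$.*

*Proof.* By Lemma 2.2, $\mathrm{TV}(q\,a(X_L),a(X_L))\to0$ for each $q$ in the support of $a(Y_1)$. The elements $q$ with this property form a group, so it holds for all $q\in Q$.

For large $L$, we can therefore couple two copies $X,X'$ of $X_L$ so that $a(gX)=a(g'X')$ except with probability $\delta/3$. On that event, $gX=fg'X'$ for some $f\in M$. Except with further probability $\delta/3$, the element $f$ lies in a fixed finite set $\Phi$. It now suffices that $u$ be $(\Phi,N)$-invariant with $N\ge3/\delta$. ∎

**Lemma 3.2.** *Let $F$ be a bounded measurable function of the path, and let $\delta>0$. Put $\mathcal G:=\sigma(uX_L,Y_{L+1},Y_{L+2},\dots)$. For each sufficiently large $L$,*
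$$\mathbf E\big|\mathbf E[F\mid\mathcal G]-\mathbf EF\big|\le\delta$$
*for all sufficiently invariant $u$.*

*Proof.* By approximation in $L^1$, we may assume that $F$ is the indicator of an event $\{Y_1=y_1,\dots,Y_k=y_k\}$ of positive probability. For $L\ge k$, we then have $\mathbf E[F\mid\mathcal G]=\mathbf E[F\mid uX_L]$. So the left side is at most twice the total variation distance between the law of $uX_L$ and its conditional law given the event.

The conditional law is that of $ugX_{L-k}$, where $g:=y_1\cdots y_k$. The unconditional law is the mixture of the laws of $ug'X_{L-k}$, with $g'$ distributed as $X_k$. Apply Lemma 3.1 to finitely many values of $g'$ that carry nearly all the mass. ∎

For probability measures $P,P'$ on $\Omega\times E^-$, let $d(P,P')$ be the infimum, over all couplings, of the expectation of
$$\begin{cases}1&\text{if }o\ne o',\\ \min(1,\|x-x'\|)&\text{if }o=o',\end{cases}$$
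where $(o,x)$ has law $P$ and $(o',x')$ has law $P'$. Thus $d$ allows a small error in the point, but not in the observation $o$. It satisfies the triangle inequality and is bounded by $\mathrm{TV}$.

Write $P*\sigma$ for the result of adding an independent variable of law $\sigma$ to the second coordinate. Clearly $d(P*\sigma,P'*\sigma)\le d(P,P')$. Let $P_u$ be the law of $(ub,u\xi)$, where $u\xi=u^-+\xi$.

**Proposition 3.3.** *For every $\kappa\in K$, we have $d(P_u,P_u*\delta_\kappa)\to0$ as $u$ becomes invariant.*

*Proof.* The set $K^*$ of all $\kappa\in E^-$ with this property is a closed subgroup. It suffices to show that $K^*$ contains the support of $\varpi$ and is $Q$-invariant.

*Step 1: $d(P_u,P_u*\varpi)\to0$.* The pairs $(b,\xi)$ and $(b,\xi')$ have the same law. So $P_u$ is also the law of $(ub,u\xi+w)$.

Given $\delta>0$, choose a function $\tilde w$ of $w$ that takes finitely many values and satisfies $\mathbf E\min(1,\|w-\tilde w\|)\le\delta$. For each value $y$, put
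$$F_y:=\mathbf P[\tilde w=y\mid Y_1,Y_2,\dots].$$
With $\mathcal G$ as in Lemma 3.2, we have $\mathbf P[\tilde w=y\mid\mathcal G]=\mathbf E[F_y\mid\mathcal G]$. Moreover, the pair
$$(ub,u\xi)=uX_L\,(b_L,\xi_L)$$
is $\mathcal G$-measurable. Apply Lemma 3.2 to the finitely many functions $F_y$. For all sufficiently invariant $u$, replacing $\tilde w$ by an independent copy changes the law of $(ub,u\xi,\tilde w)$ by at most $\delta$ in total variation. Hence $d(P_u,P_u*\varpi)\le3\delta$.

*Step 2: the support of $\varpi$ lies in $K^*$.* Let $\kappa$ be in the support and let $\delta>0$. Put $\sigma:=(\delta_0+\varpi)/2$, and let $\sigma_1$ be $\varpi$ conditioned on $\kappa+B_\delta$. These measures satisfy the hypothesis of Lemma 2.2 with $p:=\varpi(\kappa+B_\delta)$.

Compare $P_u$ successively with $P_u*\sigma^{*r}$, $\;P_u*\sigma^{*r}*\sigma_1$, $\;P_u*\sigma^{*r}*\delta_\kappa$ and $P_u*\delta_\kappa$. This gives
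$$d(P_u,P_u*\delta_\kappa)\le2r\,d(P_u,P_u*\varpi)+\mathrm{TV}(\sigma^{*r},\sigma^{*r}*\sigma_1)+\delta .$$
Choose $r$ large, and then use Step 1.

*Step 3: $K^*$ is $Q$-invariant.* Let $g\in\Gamma$ and $\kappa\in K^*$. The conjugate $u':=g^{-1}ug$ is translation by $a(g)^{-1}u$, so it becomes invariant when $u$ does. Let $g$ act diagonally on $\Omega\times E^-$. Then $gP_{u'}$ is the law of $(ugb,ug\xi)$. Writing $(b,\xi)=X_L(b_L,\xi_L)$ and using Lemma 3.1, we get
$$\mathrm{TV}(gP_{u'},P_u)\to0 .$$
On the other hand,
$$d\big(gP_{u'},(gP_{u'})*\delta_{a(g)\kappa}\big)\le\max(1,\|a(g)\|)\,d(P_{u'},P_{u'}*\delta_\kappa)\to0 .$$
Therefore $a(g)\kappa\in K^*$. ∎

We now turn this invariance into a bound on entropy. Between two given scales, the observation $ub$ leaves the translated point about as uncertain as a uniform point of $K$.

**Lemma 3.4.** *There is a constant $C$ with the following property. Let $s\in Q$ satisfy $\|s\|\le1$. Then there is $\delta>0$ such that, for all sufficiently invariant $u$, all $x\in E^-$, and all random points $W$ with $\mathbf E\min(1,\|W-u\xi\|)\le\delta$,*
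$$H\big([x+W]_s\bigm|[x+W],\,ub\big)\ge-\log\Delta(s)-C .$$
*The constant $C$ does not depend on $s$.*

*Proof.* We may assume that $E^-\ne\{0\}$, so that $\|s^{-1}\|\ge1$. For a random pair $(O,V)$ in $\Omega\times E^-$, abbreviate
$$e(O,V):=H\big([V]_s\bigm|[V],O\big).$$
By (2.3), each cell of $\mathcal P$ meets at most $N_s:=C(1+\|s^{-1}\|)^D$ members of $s\mathcal P$.

Take $\mathcal A$ from Lemma 2.3(i) for $q=s$, and let $A$ be an independent uniform element of $\mathcal A$. Put
$$(O',V'):=(ub,\;x+u\xi+A).$$
Given $(ub,u\xi)$, the variable $[V']_s$ determines $A$, while $[V']$ takes at most $C$ values. Hence
$$e(O',V')\ge\log|\mathcal A|-C\ge-\log\Delta(s)-C .\tag{3.1}$$

Put $(O,V):=(ub,x+W)$. Apply Proposition 3.3 to the finitely many points of $\mathcal A$. For all sufficiently invariant $u$, the laws of $(O,V)$ and $(O',V')$ are within $2\delta$ for $d$. So they can be coupled in such a way that the event
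$$J:=\big\{O=O',\ \|V-V'\|\le1/\|s^{-1}\|\big\}$$
satisfies $\mathbf P(J^c)\le3\delta\|s^{-1}\|$. Choose $\delta$ so that $3\delta\|s^{-1}\|\log N_s\le1$.

On $J$, both $\|V-V'\|$ and $\|s^{-1}(V-V')\|$ are at most $1$. So on $J$ the cell $[V']$ leaves at most $C$ possibilities for $[V]$, and $[V]_s$ leaves at most $C$ possibilities for $[V']_s$. Revealing whether $J$ occurs gives
$$e(O',V')\le\log2+e(O,V)+2\log C+\mathbf P(J^c)\log N_s .$$
Together with (3.1), this proves the lemma. ∎

## 4. Proof of Theorem 1.1

We keep the notation of Section 3. By Lemma 2.1, it suffices to show that $h(b)=h(\zeta)$. Put
$$\chi:=-\mathbf E\log\Delta(a(Y_1)).$$
This is the rate at which the walk contracts volume in $K$. It is nonnegative, since $\|a(X_n)\|\le1$ for all large $n$ a.s.

In outline, we translate $X_n$ by a single random $u$ that is sufficiently invariant at all the scales visited up to time $n$. Let $Z$ be the translation part of $uX_n$. Given $u\zeta$, discreteness leaves about $e^{\chi n}$ possibilities for $Z$. Given $ub$, Lemma 3.4 shows that $Z$ still has entropy about $\chi n$. So $ub$ says little more than $u\zeta$ about the translated walk, and this forces the same for the original walk.

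**Choice of parameters.** Fix $\epsilon\in(0,1)$, smaller than every nonzero $|\lambda_j|$. The constants $C$ below do not depend on $\epsilon$, or on the parameters $T$ and $n$.

We claim that for every large integer $T\ge1/\epsilon$, we have $H(a(X_T))\le\epsilon T$ and there is $s\in Q$ with
$$\|s\|\le1,\qquad-\log\Delta(s)\ge(\chi-\epsilon)T,\qquad\mathbf E\log\big(1+\|s^{-1}a(X_T)\|\big)\le\epsilon T .\tag{4.1}$$
The entropy bound is (2.2). By the law of large numbers, $a(X_T)$ has a value $s$ with
$$|s|\le CT,\qquad\ell_j(s)=\lambda_jT+o(T)\ \text{ for all } j,\qquad\log\Delta(s)=-\chi T+o(T).$$
Then (4.1) follows from (2.1) and the $L^1$ law of large numbers.

Fix such $T$ and $s$. Let $\delta$, $\Phi$ and $N$ be supplied by Lemma 3.4 for this $s$. Let $n=mT$ with $m\to\infty$, and put
$$q_i:=a(X_{iT}),\qquad\mathbf q_i:=(q_1,\dots,q_i).$$

With $C_0:=1+\mathbf E|Y_1|$ and $\lambda_j^+:=\max(\lambda_j,0)$, define
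$$Q_n:=\big\{q\in Q:\ |q|\le C_0n\ \text{ and }\ \ell_j(q)\le(\lambda_j^++\epsilon)n\text{ for all }j\big\}.$$
This set has polynomial size in $n$. By the strong law, with probability tending to $1$ it contains $a(X_k)$ for every $k\le n$. Set
$$u:=\sum_{q\in Q_n}\sum_{f\in\Phi}c_{q,f}\,qf ,$$
where the $c_{q,f}$ are uniform on $\{0,\dots,N-1\}$, independent of one another and of the path. Shifting one coefficient by $1$ changes its law by $1/N$ in total variation. Therefore
$$q^{-1}u\ \text{ is $(\Phi,N)$-invariant for every }q\in Q_n .\tag{4.2}$$

Finally, put
$$Z:=u+t(X_n)\in R,\qquad O:=ub,\qquad\Theta:=u\zeta .$$
The variable $Z$ has finite entropy, and $\Theta$ is a function of $O$. The pair $(Z,q_m)$ is equivalent to the group element $uX_n$.

**Step 1: the translation loses no information.** We claim that
$$I(X_n;b\mid\zeta)\le H(q_m)+H(Z\mid\Theta,q_m)-H(Z\mid O,q_m).\tag{4.3}$$

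First, $I(X_n;b\mid\zeta)\le H(q_m)+I(X_n;b\mid\zeta,q_m)$. Since $u$ is independent of the path and acts bijectively,
$$\begin{aligned}I(X_n;b\mid\zeta,q_m)&=I(Z;O\mid\Theta,q_m,u)\\&\le I(Z,u\,;O\mid\Theta,q_m)\\&=I(Z;O\mid\Theta,q_m)+I(u;O\mid Z,\Theta,q_m).\end{aligned}$$
The last term vanishes. Indeed, $(O,\Theta)=uX_n\,(b_n,\zeta_n)$ is conditionally independent of $u$ given $uX_n$. Since $\Theta$ is a function of $O$, we obtain (4.3).

**Step 2: an upper bound given $\Theta$.** We claim that for all large $n$,
$$H(Z\mid\Theta,q_m)\le(\chi+C\epsilon)n .\tag{4.4}$$

Write $q:=q_m$, and let $Z_j$ be the component of $Z$ in $E_j$. Let $G$ be the event that all of the following hold:

(i) $\|Z_j\|\le e^{(\lambda_j^++3\epsilon)n}$ for all $j$;

(ii) $\|\xi_n\|\le e^{\epsilon n}$;

(iii) $|q|\le C_0n$, $\;|\ell_j(q)-\lambda_jn|\le\epsilon n$ for all $j$, and $-\log\Delta(q)\le(\chi+\epsilon)n$.

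Then $\mathbf P(G)\to1$. For (i), note that $u$ and $t(X_n)=\sum_{k\le n}a(X_{k-1})t(Y_k)$ are sums of polynomially many terms. Each term is bounded by (2.1), using the definition of $Q_n$ and the fact that $\max_{k\le n}|Y_k|=o(n)$ a.s. Property (ii) holds with probability tending to $1$ because $\xi_n$ has a fixed law, and (iii) by the law of large numbers.

Suppose that $G$ occurs and $n$ is large. Then $\|q\|\le1$. The point
$$u\xi=Z^-+q\xi_n$$
lies in the coset $\Theta$ and has norm at most $e^{4\epsilon n}$. By Lemma 2.3(ii), it lies in one of at most $e^{(\chi+C\epsilon)n}$ sets $x+qB_2$, and these sets are determined by $(\Theta,q)$.

For the corresponding $x$, the component of $q^{-1}Z$ in $E^-$ is within $2+e^{\epsilon n}$ of $q^{-1}x$. By (i), (iii) and (2.1), its component in $E^+$ has norm at most $e^{5\epsilon n}$. Since $q^{-1}Z$ belongs to the discrete group $R$, each $x$ leaves at most $e^{C\epsilon n}$ possibilities for $Z$. So on $G$, the pair $(\Theta,q)$ confines $Z$ to a set of size at most $e^{(\chi+C\epsilon)n}$.

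To handle $G^c$, put $S:=\sum_{k\le n}|Y_k|$. For large $n$ we always have $\|Z\|\le e^{C(n+S)}$, so $S$ confines $Z$ to at most $e^{C(n+S)}$ points of $R$. Therefore
$$H(Z\mid\Theta,q)\le\log2+H(S)+(\chi+C\epsilon)n+C\,\mathbf E[\,n+S;\,G^c\,].$$
Here $H(S)=O(\log n)$. The last term is $o(n)$, because $S/n$ is uniformly integrable. This proves (4.4).

**Step 3: a lower bound given $O$.** We claim that for all large $n$,
$$H(Z\mid O,q_m)\ge(\chi-C\epsilon)n .\tag{4.5}$$

Define
$$\varphi_i:=H\big([Z^-]_{q_i}\bigm|O,\mathbf q_i\big),\qquad e_i:=H\big([Z^-]_{q_is}\bigm|[Z^-]_{q_i},O,\mathbf q_i\big).$$
These quantities are finite and nonnegative, and $H(Z\mid O,q_m)\ge\varphi_m$. We compare $\varphi_{i+1}$ with $\varphi_i$ by three inequalities.

By (2.3), a member of $q_{i+1}\mathcal P$ meets at most $C(1+\|s^{-1}q_i^{-1}q_{i+1}\|)^D$ members of $q_is\mathcal P$. Since $q_i^{-1}q_{i+1}$ has the law of $a(X_T)$, (4.1) gives
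$$\varphi_{i+1}\ge H\big([Z^-]_{q_is}\bigm|O,\mathbf q_{i+1}\big)-C-C\epsilon T .$$
Since $H(q_{i+1}\mid\mathbf q_i)=H(a(X_T))\le\epsilon T$,
$$H\big([Z^-]_{q_is}\bigm|O,\mathbf q_{i+1}\big)\ge H\big([Z^-]_{q_is}\bigm|O,\mathbf q_i\big)-\epsilon T .$$
Since $\|s\|\le1$, a member of $q_is\mathcal P$ meets at most $C$ members of $q_i\mathcal P$. The chain rule then gives
$$H\big([Z^-]_{q_is}\bigm|O,\mathbf q_i\big)\ge\varphi_i+e_i-C .$$
Combining these and using $\epsilon T\ge1$, we get
$$\varphi_{i+1}\ge\varphi_i+e_i-C\epsilon T .\tag{4.6}$$

It remains to bound $e_i$ from below. Choose $m_0$ so that
$$\mathbf E\min\big(1,\|(X_k0)^--\xi\|\big)\le\delta\qquad\text{for all }k\ge m_0T .$$
Let $i\le m-m_0$. Conditioning further on $Y_1,\dots,Y_{iT}$ can only decrease $e_i$. Fix values of these steps for which $q_i\in Q_n$, and write
$$g:=X_{iT},\qquad u':=g^{-1}ug,\qquad W:=\big(u'g^{-1}X_n0\big)^- .$$
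By (4.2), the translation $u'$ is $(\Phi,N)$-invariant. It is independent of the steps after time $iT$. Also,
$$O=g\,u'b_{iT},\qquad q_i^{-1}Z^-=q_i^{-1}t(g)^-+W .$$
The difference $W-u'\xi_{iT}$ has the law of $(X_{n-iT}0)^--\xi$.

We may therefore apply Lemma 3.4 to the walk that starts at time $iT$, with $u'$ in place of $u$ and $x:=q_i^{-1}t(g)^-$. The conditional entropy in question is at least $-\log\Delta(s)-C$. By (4.1), this is at least $(\chi-C\epsilon)T$. Averaging over the first $iT$ steps gives
$$e_i\ge\mathbf P[q_i\in Q_n]\,\max(\chi-C\epsilon,0)\,T\qquad(0\le i\le m-m_0).$$
The probability on the right tends to $1$ uniformly in $i$. Summing (4.6) over $0\le i<m$ proves (4.5).

**Conclusion.** Insert (4.4) and (4.5) into (4.3). By Lemma 2.1 and (2.2),
$$n\big(h(b)-h(\zeta)\big)\le O(\log n)+C\epsilon n .$$
Let $n\to\infty$ and then $\epsilon\to0$. We obtain $h(b)=h(\zeta)$, so $b$ and $\xi+K$ generate the same $\sigma$-field. ∎

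## 5. Lamplighter, Baumslag–Solitar and Polycyclic Groups

In each example we need only exhibit $E$ and $R$ and list the closed invariant subgroups of $E^-$. Such a subgroup is a module over the closure of the ring generated by $Q$.

*Proof of Corollary 1.2.* We begin with (b). Let $S$ consist of $\infty$ and the finitely many primes that occur in the coefficients of the generators of $\Gamma$. Take $E:=\prod_{v\in S}\mathbb Q_v$, and let $R$ be the ring of $S$-integers, embedded diagonally.

Let $P$ be the set of primes at which some element of $Q$ is not a unit. The ring generated by $Q$ is $\mathbb Z[1/p:p\in P]$. The contracted places lie in $P\cup\{\infty\}$, and by the product formula they do not exhaust this set. By strong approximation, the ring is dense in the ring $E^-$. So each closed invariant subgroup is an ideal of $E^-$, that is, a product of some of its factors. This proves (b).

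For (c), take $E:=\mathbb R^d$ and $R:=\mathbb Z^d$. If the projection of $\mu$ to $\mathbb Z$ has mean zero, then $E^-=\{0\}$. Otherwise $E^-$ is the subspace contracted by $A$ or by $A^{-1}$, according to the sign of the mean.

Let $K$ be a closed invariant subgroup of $E^-$, and let $V$ be its identity component. Then $V$ is an invariant subspace. The group $K/V$ is a discrete subgroup of $E^-/V$ preserved by a contracting automorphism, so it is trivial. Thus $K=V$. A matrix without repeated eigenvalues has at most $2^d$ invariant subspaces, which proves (c).

For (a), realize $\mathbb Z_p\wr\mathbb Z$ as the group of maps $x\mapsto\tau^kx+f$, where $k\in\mathbb Z$ and $f\in R:=\mathbb F_p[\tau,\tau^{-1}]$. The ring $R$ is discrete in
$$E:=\mathbb F_p((\tau))\times\mathbb F_p((\tau^{-1})).$$
When the mean is nonzero, $E^-$ is one of these two fields, and $\xi$ is the final configuration of lamps. Since $R$ is dense in that field, the only closed invariant subgroups are $\{0\}$ and $E^-$.

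The same dichotomy holds in the other two cases. For $BS(1,p)$ it follows from the proof of (b), with $E^-$ equal to $\mathbb R$ or $\mathbb Q_p$. For $\mathbb Z^2\rtimes_A\mathbb Z$ it follows from the proof of (c), with $E^-$ a line.

In all three cases $\xi$ is not constant, since otherwise $\Gamma$ would fix a point of $E^-$ while containing nonzero translations of it. So the Poisson boundary is prime. When the mean is zero, $E^-=\{0\}$ and every boundary is trivial. ∎

*Proof of Corollary 1.3.* Let $S$ consist of the archimedean places of $\mathbb Q(\theta)$ and the primes dividing $\theta$. Let $E$ be the product of the corresponding completions, and let $R$ be the ring of $S$-integers. Let $\mu$ be uniform on the two given maps.

Since $\theta$ is a Pisot number, the only place at which $|\theta|>1$ is the given real embedding. Hence $E^-=\mathbb R$, and $\xi$ has law $\nu$. The only closed subgroups of $\mathbb R$ invariant under $\theta^{\pm1}$ are $\{0\}$ and $\mathbb R$.

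The random point $b:=\big(f(\gamma^{-1}\xi)\big)_{\gamma\in\Gamma}$ of $\mathbb R^\Gamma$ is a boundary for the shift action, and it is not constant. By Theorem 1.1, it determines $\xi$ a.s. ∎

Discreteness enters the proof only in Step 2 of Section 4. It ensures that making $u$ invariant at all scales costs no more entropy than those scales can hold. For simple random walk on $\mathbb Z_2\wr\mathbb Z^3$, the natural choice of $u$ randomizes about $n^{3/2}$ lamps in order to cover $n$ steps, and our count fails. We do not know whether the final configuration of lamps is prime in that case.
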